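\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\oo}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\tl}[1]{\widetilde{#1}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{charzero*}{Theorem on Cohomological Dimension in Characteristic Zero}
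\newtheorem*{holonomic*}{Theorem on Holonomic Complexes}
\newtheorem*{charp*}{Theorem on Cohomological Dimension in Positive Characteristic}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cohomological dimension of open subsets of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F17, 14K05, 14B15, 14F10}
\keywords{Cohomological dimension, abelian varieties, holonomic $\mc{D}$--modules}

\begin{abstract}
For an arbitrary closed subset $Y$ of a $g$--dimensional abelian variety $A$, we determine the coherent cohomological dimension of $A\setminus Y$. Over $\bb{C}$ it equals $g-1-\nu$, where $\nu$ is the first degree in which the preimage of $Y$ in the universal cover of $A$ has non-zero reduced rational homology. In positive characteristic it is determined by the action of Frobenius on the cohomology of the twists of the ideal sheaf of $Y$ by $\Pic^0(A)$. These are the counterparts for abelian varieties of the theorems of Ogus and of Hartshorne and Speiser for projective space.
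\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth projective variety over an algebraically closed field, let $Y\subsetneq X$ be a closed subset, and write $U=X\setminus Y$. The \defi{cohomological dimension} $\cd(U)$ is the largest $i$ such that $H^i(U,\mc{F})\neq 0$ for some coherent sheaf $\mc{F}$. The problem of computing it from the geometry of $Y$ goes back to Grothendieck and Hartshorne \cite{Har68,Har70}. When $X$ is a projective space, it was solved by Ogus in characteristic zero \cite{Ogu73}, and by Hartshorne and Speiser in positive characteristic \cite{HS77}. When $X$ is an abelian variety of dimension $g$, the inequality $\cd(U)\leq g-2$ was analyzed by Speiser \cite{Spe73}, building on the work of Hironaka and Matsumura on formal functions \cite{HM68}. As far as we know, there was no general criterion for $\cd(U)\leq c$ in the range $0<c<g-2$. In this paper we solve the problem for all abelian varieties $A$ and all closed subsets $Y$.

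Suppose first that the ground field is $\bb{C}$. We write $\tl{Y}\subset\bb{C}^g$ for the preimage of $Y$ in the universal cover of $A$, and define
\begin{equation}\label{eq:defnu}
\nu(Y)=\min\{i\geq -1:\tl{H}_i(\tl{Y},\bb{Q})\neq 0\},
\end{equation}
with the usual convention $\tl{H}_{-1}(\emptyset,\bb{Q})=\bb{Q}$.

\begin{charzero*}[Theorem~\ref{thm:charzero}]
For every closed subset $Y\subsetneq A$ of a complex abelian variety of dimension $g$, we have
\[\cd(A\setminus Y)=g-1-\nu(Y).\]
This is also the largest $i$ such that $H^{g+i}(A\setminus Y,\bb{L})\neq 0$ for some rank one complex local system $\bb{L}$ on $A$.
\end{charzero*}

Ogus's criterion in projective space combines a global condition on the cohomology of $Y$ with local conditions on its singularities. On an abelian variety no separate local condition is needed, and $\cd(U)$ depends only on the homotopy type of the map $Y\to A$. A topological answer should not be taken for granted: Serre found an open subset of a ruled surface over an elliptic curve which is biholomorphic to $(\bb{C}^*)^2$ and has cohomological dimension one \cite[Ch.~VI]{Har70}.

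In Corollary~\ref{cor:applications} we deduce that $\cd(U)\leq 2c-2$ when $Y$ is smooth of codimension $c$ with ample normal bundle. We also characterize the smooth subvarieties of $A$ that are ample in the sense of Ottem \cite{Ott12}, and we prove for open subsets of $A$ the inequality between \'etale and coherent cohomological dimension proposed by Lyubeznik \cite{Lyu02}.

We obtain the formula for $\cd(U)$ by applying the next result to the complex $Rj_*\mc{O}_U$, where $j:U\to A$ is the inclusion. De Rham complexes are placed in degrees $-g,\cdots,0$, and a \defi{flat line bundle} is a line bundle with an integrable connection.

\begin{holonomic*}[Theorem~\ref{thm:holonomic}]
Let $M$ be a bounded complex of $\mc{D}_A$--modules with holonomic cohomology, and let $c\in\bb{Z}$. The following are equivalent:
\begin{enumerate}
\item $H^i(A,M\oo^L\mc{F})=0$ for all $i>c$ and all coherent sheaves $\mc{F}$.
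\item $H^i(A,\DR(M\oo\mc{L}))=0$ for all $i>c$ and all flat line bundles $\mc{L}$.
\end{enumerate}
\end{holonomic*}

The difficulty is that (2) involves only numerically trivial twists, whereas (1) allows arbitrarily negative ones. To pass from one to the other we convolve $M$ with coherent sheaves supported on an abelian subvariety $B$. This produces complexes of $\mc{D}_A$--modules which are coherent, but usually far from holonomic. We take $B$ minimal among the subvarieties for which these complexes reach the largest possible cohomological degree, and show that the cohomology module in that degree is holonomic and locally constant along the cosets of $B$. It is therefore detected by a character of $\pi_1(B)$. Convolution and the Gauss map of a characteristic variety are familiar from the generic vanishing theory of \cite{FK00,KW15,Sch15}, which concerns the groups in~(2).

In characteristic $p>0$ the role of topology is played by Frobenius. If $\mc{I}$ is the ideal sheaf of $Y$ and $P$ is a line bundle, raising sections to the power $p^e$ induces maps
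\begin{equation}\label{eq:frobenius}
F^e:H^j(A,\mc{I}\oo P)\lra H^j(A,\mc{I}\oo P^{p^e}).
\end{equation}

\begin{charp*}[Theorem~\ref{thm:charp}]
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field of characteristic $p>0$, let $Y\subsetneq A$ be closed, and let $0\leq r\leq g$. Then $\cd(A\setminus Y)\leq g-r$ if and only if there exists $e\geq 1$ such that \eqref{eq:frobenius} is zero for all $j<r$ and all $P\in\Pic^0(A)$.
\end{charp*}

Here we borrow two ideas from generic vanishing theory: Hacon's use of Serre vanishing on the dual abelian variety \cite{Hac04}, and the exchange of Frobenius with Verschiebung exploited by Hacon and Patakfalvi \cite{HP16}.

The remaining sections are arranged as follows. Section~\ref{sec:prelim} collects what we need about cohomological dimension, the Fourier--Mukai transform and $\mc{D}$--modules. In Section~\ref{sec:convolution} we study the convolution of a holonomic complex with a coherent sheaf, and in Section~\ref{sec:holonomic} we use it to prove the theorem on holonomic complexes. We compute $\cd(U)$ over $\bb{C}$ in Section~\ref{sec:charzero}, and in positive characteristic in Section~\ref{sec:charp}.

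\section{Preliminaries}\label{sec:prelim}

\subsection{Cohomological dimension {\cite[Ch.~III]{Har70}}}\label{subsec:cd}
In what follows $A$ is an abelian variety of dimension $g$ over an algebraically closed field $k$, and $U=A\setminus Y$ is a non-empty open subset. Every coherent sheaf on $U$ extends to $A$, and the vanishing of $H^i(U,-)$ for $i>\cd(U)$ holds for quasi-coherent sheaves as well. If $L$ is an ample line bundle on $A$, then every coherent sheaf is a quotient of a sum of negative powers of $L$. Descending induction on $i$ gives
\begin{equation}\label{eq:testcd}
\cd(U)\leq c\iff H^i(U,L^{-n})=0\text{ for all }i>c\text{ and }n\geq 1.
\end{equation}

For a bounded complex $K$ we write $\mc{H}^i(K)$ for its cohomology sheaves, and $\tp(K)$ for the largest $i$ with $\mc{H}^i(K)\neq 0$. Over a noetherian ring, the top cohomology of a complex commutes with passing to derived fibers. If the cohomology of $K$ is finitely generated, Nakayama's lemma then gives
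\begin{equation}\label{eq:nakayama}
\tp(K)=\max\{\tp(K\oo^L k(x)):x\text{ a closed point}\}.
\end{equation}

\subsection{The Fourier--Mukai transform {\cite{Muk81}}}\label{subsec:FM}
Let $\hat{A}=\Pic^0(A)$, let $\mc{P}$ be the Poincar\'e bundle on $A\times\hat{A}$, and define $\Phi(E)=Rp_{2*}(p_1^*E\oo\mc{P})$ for a bounded complex $E$ of quasi-coherent sheaves. The derived fiber of $\Phi(E)$ at $P$ is $R\Gamma(A,E\oo P)$. Writing $\hat{\Phi}$ for the transform in the other direction, we have natural isomorphisms
\begin{gather}
\hat{\Phi}(\Phi(E))\simeq(-1)^*E[-g],\label{eq:inversion}\\
R\Gamma(A,E\oo^L E')\simeq R\Gamma(\hat{A},\Phi(E)\oo^L(-1)^*\Phi(E'))[g].\label{eq:parseval}
\end{gather}
For an isogeny $\varphi$ with dual $\hat{\varphi}$ we have
\begin{equation}\label{eq:isogeny}
\Phi(\varphi_*E)\simeq\hat{\varphi}^*\Phi(E),
\end{equation}
and $\varphi_*\mc{O}$ is an iterated extension of line bundles in $\Pic^0$. If $L$ is ample, with associated isogeny $\varphi_L:A\to\hat{A}$, then $\Phi(L)$ is a vector bundle and
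\begin{equation}\label{eq:ample}
\varphi_L^*\Phi(L)\simeq H^0(A,L)\oo L^{-1}.
\end{equation}

\subsection{$\mc{D}$--modules {\cite{HTT08}}}\label{subsec:Dmod}
From here through Section~\ref{sec:charzero} we take $k=\bb{C}$. Let $\mf{a}$ be the space of invariant vector fields on $A$, and let $V=\mf{a}^*=H^0(A,\Omega^1_A)$, so that $T^*A=A\times V$. A $\mc{D}_A$--module is a quasi-coherent sheaf with an action of the abelian Lie algebra $\mf{a}$ satisfying the Leibniz rule.

A coherent $\mc{D}_A$--module $M$ has a good filtration, and $\gr M$ defines a coherent sheaf on $A\times V$ whose support is the \defi{characteristic variety} $\Ch(M)$. Every component of $\Ch(M)$ has dimension at least $g$, and $M$ is \defi{holonomic} if $\dim\Ch(M)\leq g$. We call a bounded complex of $\mc{D}_A$--modules coherent (resp.\ holonomic) if its cohomology modules are, and we define its characteristic variety to be the union of theirs. For $\omega\in V$ we let
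\[\Ch(M)_{\omega}=\{x\in A:(x,\omega)\in\Ch(M)\}.\]
We will use the fact that if a complex $C$ has an exhaustive increasing filtration which is bounded below, then for the induced filtration on cohomology
\begin{equation}\label{eq:subquotient}
\gr\mc{H}^i(C)\text{ is a subquotient of }\mc{H}^i(\gr C).
\end{equation}

Let $B\subset A$ be an abelian subvariety of dimension $b$, with Lie algebra $\mf{b}$ and quotient map $f:A\to\bar{A}=A/B$. We write $V_B\subset V$ for the space of forms vanishing on $B$, so that $T^*\bar{A}=\bar{A}\times V_B$. The complex of sheaves underlying the direct image $f_+M$ is $Rf_*\Kos(\mf{b};M)$, where the Koszul complex for the action of $\mf{b}$ is placed in degrees $-b,\cdots,0$. In particular
\begin{equation}\label{eq:topf+}
\mc{H}^{q+b}(f_+M)=\mc{H}^b(f_+\mc{H}^q(M))\quad\text{whenever }\tp(M)\leq q.
\end{equation}
The functor $f_+$ preserves holonomic complexes. The de Rham complex is $\DR(M)=\Kos(\mf{a};M)$, and for a flat line bundle $\bar{\mc{L}}$ on $\bar{A}$ we have
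\begin{equation}\label{eq:projection}
H^i(\bar{A},\DR(f_+M\oo\bar{\mc{L}}))=H^i(A,\DR(M\oo f^*\bar{\mc{L}})).
\end{equation}
Flat line bundles on $A$ correspond, through their monodromy, to characters $\pi_1(A)\to\bb{C}^*$.

\subsection{Two lemmas on holonomic complexes}\label{subsec:lemmas}
For $\omega\in V$, let $A_{\omega}$ be the largest abelian subvariety of $A$ on which $\omega$ vanishes. Both parts of the following lemma are known (for the first, compare \cite{CK22}), and we include the short argument.

\begin{lemma}\label{lem:gauss}
Let $M$ be a holonomic complex on $A$.

(a) For every $\omega\in V$, the set $\Ch(M)_{\omega}$ is contained in a finite union of cosets of $A_{\omega}$.

(b) For $B$ and $f$ as above, the image of $\Ch(M)\cap(A\times V_B)$ under $f\times\id$ is a closed conic isotropic subset of $T^*\bar{A}$.
\end{lemma}

\begin{proof}
There is a finite stratification of $A$ by smooth locally closed subvarieties such that $\Ch(M)$ lies in the union of the conormal bundles of the strata.

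(a) Let $W$ be an irreducible component of $\Ch(M)_{\omega}$. A dense open subset of $W$ lies in a single stratum, so $\omega$ restricts to zero on the smooth locus of $W$. For $n\gg 0$ the alternating sum map $W^{2n}\to A$ has as image the abelian subvariety generated by $W-W$. The pull-back of $\omega$ along this map is generically zero, so by generic smoothness $\omega$ vanishes on that subvariety. Hence $W-W\subset A_{\omega}$.

(b) The canonical $1$--form of $T^*A$ vanishes on each conormal bundle, and therefore on a dense open subset of each component of $\Ch(M)\cap(A\times V_B)$. Its restriction to $A\times V_B$ is the pull-back of the canonical $1$--form of $T^*\bar{A}$. We conclude again by generic smoothness.
\end{proof}

To a complex $M$ of $\mc{D}_A$--modules we attach the invariants
\begin{align*}
\cd(M)&=\sup\{i:H^i(A,M\oo^L\mc{F})\neq 0\text{ for some coherent sheaf }\mc{F}\},\\
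\td(M)&=\sup\{i:H^i(A,\DR(M\oo\mc{L}))\neq 0\text{ for some flat line bundle }\mc{L}\}.
\end{align*}
The next lemma is a consequence of the Fourier transform of Laumon and Rothstein \cite{Lau96,Rot96}, and a much more precise statement appears in \cite{Sch15}.

\begin{lemma}\label{lem:toptd}
Every holonomic complex $M$ satisfies $\tp(M)\leq\td(M)$.
\end{lemma}

\begin{proof}
Let $S\subset\hat{A}$ be an affine open subset. The moduli space of flat line bundles is a $V$--torsor over $\hat{A}$. A section over $S$ gives an integrable connection $\nabla$ on $\mc{P}|_{A\times S}$ relative to $S$, which makes
\[C=R\Gamma(A\times S,p_1^*M\oo\mc{P})=R\Gamma(S,\Phi(M))\]
a complex of modules over $\mc{O}(S)\oo\Sym\mf{a}=\mc{O}(S\times V)$. Its cohomology is finitely generated: it suffices to check this when $M$ is a module with a good filtration, and then it follows from \eqref{eq:subquotient} and the properness of $A$.

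The derived fiber of $C$ at $(P,\omega)$ is $R\Gamma(A,\DR(M\oo\mc{L}))$ for $\mc{L}=(P,\nabla-\omega)$. By \eqref{eq:nakayama} we get $\tp(\Phi(M))\leq\td(M)$. Since $\hat{\Phi}$ raises the top degree by at most $g$, the lemma follows from \eqref{eq:inversion}.
\end{proof}

\section{Convolution with coherent sheaves}\label{sec:convolution}

In this section we assemble the cohomology of the twists of $M$ by all translates of a coherent sheaf into one complex of $\mc{D}_A$--modules. Our aim is to describe the characteristic variety of its top cohomology.

Let $m:A\times A\to A$ be the addition map. For a bounded complex $M$ of $\mc{D}_A$--modules and a coherent sheaf $\mc{F}$, we define their \defi{convolution} by
\[M*\mc{F}=Rm_*(M\boxtimes\mc{F}).\]
We let $\xi\in\mf{a}$ act through the first factor. Since the vector field $(\xi,0)$ lifts $\xi$ along $m$, this makes $M*\mc{F}$ a complex of $\mc{D}_A$--modules. Concretely, fix a finite affine open cover $\{A_{\alpha}\}$ of $A$. The restriction of $m$ to each $A\times A_{\alpha}$ is affine, and we obtain $M*\mc{F}$ by applying $m_*$ to the \v{C}ech complex of $M\boxtimes\mc{F}$ for the cover $\{A\times A_{\alpha}\}$. This construction is exact in both arguments. Coherent sheaves on abelian subvarieties will be regarded as sheaves on $A$.

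\begin{lemma}\label{lem:formal}
(a) The derived fiber of $M*\mc{F}$ at the origin is $R\Gamma(A,M\oo^L(-1)^*\mc{F})$.

(b) If $\mc{L}$ is a flat line bundle with underlying line bundle $P$, then
\[(M*\mc{F})\oo\mc{L}\simeq(M\oo\mc{L})*(\mc{F}\oo P).\]

(c) Let $B',B''$ be abelian subvarieties with finite intersection, and let $\mu:B'\times B''\to A$ be the addition map. For coherent sheaves $\mc{F}'$ on $B'$ and $\mc{F}''$ on $B''$ we have
\[(M*\mc{F}')*\mc{F}''\simeq M*\mu_*(\mc{F}'\boxtimes\mc{F}'').\]

(d) If $\mc{F}$ is a coherent sheaf on $B$ and $f:A\to A/B$ is the quotient map, then as complexes of sheaves
\[f_+(M*\mc{F})\simeq f_+M\oo_{\bb{C}}R\Gamma(B,\mc{F}).\]
\end{lemma}

\begin{proof}
Part (a) is base change for the flat morphism $m$. Part (b) follows from the projection formula and the isomorphism of flat bundles $m^*\mc{L}\simeq\mc{L}\boxtimes\mc{L}$. In (c) the map $\mu$ is finite, and both sides are the derived push-forward of $M\boxtimes\mc{F}'\boxtimes\mc{F}''$ along the sum map, with $\mf{a}$ acting on the first factor. In (d), the left side is $R(f\circ m)_*(\Kos(\mf{b};M)\boxtimes\mc{F})$. Since $f\circ m=f\circ p_1$ on $A\times B$, the K\"unneth formula identifies it with the right side.
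\end{proof}

\begin{lemma}\label{lem:estimate}
Let $M$ be a coherent $\mc{D}_A$--module, and let $\mc{F}$ be a coherent sheaf on an abelian subvariety $B$. The $\mc{D}_A$--modules $\mc{H}^i(M*\mc{F})$ are coherent. If $(a,\omega)\in\Ch(\mc{H}^i(M*\mc{F}))$, then the set
\[\Ch(M)_{\omega}\cap(a+B)\]
is non-empty and has dimension at least $i$.
\end{lemma}

\begin{proof}
A good filtration on $M$ induces a filtration on the \v{C}ech complex defining $M*\mc{F}$. Let $\mc{G}$ be the coherent sheaf on $A\times V$ associated with $\gr M$. The $i$-th cohomology of the associated graded complex corresponds to $R^i\rho_*(\mc{G}\boxtimes\mc{F})$, where
\[\rho:(A\times V)\times B\lra A\times V,\qquad\rho(x,\omega,y)=(x+y,\omega).\]
This sheaf is coherent because $\rho$ is proper. By \eqref{eq:subquotient}, the induced filtration on $\mc{H}^i(M*\mc{F})$ is good, and its characteristic variety lies in the support of $R^i\rho_*(\mc{G}\boxtimes\mc{F})$.

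The fiber of the support of $\mc{G}\boxtimes\mc{F}$ over $(a,\omega)$ embeds in $\Ch(M)_{\omega}\cap(a+B)$. By the theorem on formal functions, $R^i\rho_*$ vanishes at $(a,\omega)$ if this set is empty or has dimension less than $i$.
\end{proof}

For a coherent complex $M$ we have a spectral sequence of $\mc{D}_A$--modules
\begin{equation}\label{eq:spectral}
E_2^{i,j}=\mc{H}^i(\mc{H}^j(M)*\mc{F})\Longrightarrow\mc{H}^{i+j}(M*\mc{F}).
\end{equation}
Together with Lemma~\ref{lem:estimate}, it shows that for $\mc{F}$ coherent on $B$ the complex $M*\mc{F}$ is coherent, and that
\begin{equation}\label{eq:Chconvolution}
\Ch(M*\mc{F})_{\omega}\subset\Ch(M)_{\omega}+B\quad\text{for all }\omega\in V.
\end{equation}

For a non-zero coherent complex $M$ and an abelian subvariety $B$, we define
\[q_B(M)=\max\{\tp(M*\mc{F}):\mc{F}\text{ a coherent sheaf on }B\}.\]
This integer lies between $\tp(M)$ and $\tp(M)+\dim B$, and it can only increase when $B$ is enlarged. Lemma~\ref{lem:formal}(a) gives
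\begin{equation}\label{eq:cdq}
\cd(M)\leq q_A(M).
\end{equation}
The following theorem is the key step of the paper.

\begin{theorem}\label{thm:top}
Let $M$ be a non-zero holonomic complex and let $q=q_A(M)$. Let $B$ be minimal among the abelian subvarieties with $q_B(M)=q$, and let $f:A\to\bar{A}=A/B$ be the quotient map. For every coherent sheaf $\mc{F}$ on $B$, the module $N=\mc{H}^q(M*\mc{F})$ is holonomic. Moreover, there is a closed conic Lagrangian subset $\Lambda\subset T^*\bar{A}$, empty if $N=0$, such that
\begin{equation}\label{eq:ChN}
\Ch(N)=(f\times\id)^{-1}(\Lambda)\subset A\times V_B.
\end{equation}
\end{theorem}

\begin{proof}
We first show that $\Ch(N)_{\omega}$ is empty for every $\omega\notin V_B$. Let $B'$ be the identity component of $A_{\omega}\cap B$. Since $\omega$ does not vanish on $B$, we have $B'\subsetneq B$. By Poincar\'e reducibility there is an abelian subvariety $B''\subset B$ such that addition $\mu:B'\times B''\to B$ is an isogeny. The identity component of $A_{\omega}\cap B''$ lies in $B'\cap B''$, so
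\begin{equation}\label{eq:finite}
A_{\omega}\cap B''\text{ is finite.}
\end{equation}

The sheaf $\mu^*\mc{F}$ is a quotient of $\mc{F}'\boxtimes\mc{F}''$, where $\mc{F}'$ and $\mc{F}''$ are suitable sums of negative line bundles on $B'$ and $B''$. Since $\mc{F}$ is a direct summand of $\mu_*\mu^*\mc{F}$, it is a quotient of $\mu_*(\mc{F}'\boxtimes\mc{F}'')$. The functor $\mc{H}^q(M*-)$ is right exact, because $\mc{H}^{q+1}(M*-)=0$. By Lemma~\ref{lem:formal}(c), $N$ is thus a quotient of
\[\mc{H}^q(M'*\mc{F}''),\quad\text{where }M'=M*\mc{F}'.\]

The minimality of $B$ gives $\tp(M')\leq q_{B'}(M)<q$. It follows from \eqref{eq:spectral} that $\mc{H}^q(M'*\mc{F}'')$ has a finite filtration by subquotients of the modules
\begin{equation}\label{eq:pieces}
\mc{H}^i(\mc{H}^{q-i}(M')*\mc{F}''),\quad i\geq 1.
\end{equation}
Since $B'\subset A_{\omega}$, \eqref{eq:Chconvolution} and Lemma~\ref{lem:gauss}(a) show that $\Ch(M')_{\omega}$ is contained in finitely many cosets of $A_{\omega}$. By \eqref{eq:finite}, it meets every coset of $B''$ in a finite set. Lemma~\ref{lem:estimate} now shows that the characteristic varieties of the modules \eqref{eq:pieces} contain no point of the form $(a,\omega)$, so the same holds for $N$.

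We have shown that $\Ch(N)\subset A\times V_B$. Combining this with \eqref{eq:Chconvolution}, we get
\[\Ch(N)\subset(f\times\id)^{-1}(\Lambda'),\quad\text{where }\Lambda'=(f\times\id)\bigl(\Ch(M)\cap(A\times V_B)\bigr).\]
By Lemma~\ref{lem:gauss}(b), $\Lambda'$ is isotropic, so its preimage has dimension at most $\dim\bar{A}+\dim B=g$. Every component of $\Ch(N)$ has dimension at least $g$, and must therefore be the full preimage of a component of $\Lambda'$ of dimension $\dim\bar{A}$. We take $\Lambda$ to be the union of the components that occur in this way.
\end{proof}

\section{Cohomological dimension of holonomic complexes}\label{sec:holonomic}

We now use Theorem~\ref{thm:top} to compare the invariants $\cd(M)$ and $\td(M)$. The first step is to see that a module satisfying \eqref{eq:ChN} is detected by a flat line bundle. This is a weak form of the description of holonomic modules of Euler characteristic zero in \cite{Sch15}, and it has a direct proof.

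\begin{lemma}\label{lem:detect}
Let $B\subset A$ be an abelian subvariety of dimension $b$, with quotient map $f:A\to\bar{A}$. Suppose that $N\neq 0$ is a holonomic module satisfying \eqref{eq:ChN} for a closed conic Lagrangian subset $\Lambda\subset T^*\bar{A}$. There exists a flat line bundle $\mc{L}$ on $A$ with $\mc{H}^b(f_+(N\oo\mc{L}))\neq 0$.
\end{lemma}

\begin{proof}
The set $\Lambda$ is the union of the conormal varieties of finitely many irreducible closed subsets of $\bar{A}$. Choose one which is maximal for inclusion, and remove from $\bar{A}$ its singular locus as well as all the others. We obtain an open set $W$ over which $\Lambda$ is the conormal bundle of a non-empty smooth closed subvariety $S\subset W$.

Over $f^{-1}(W)$, the characteristic variety of $N$ is then the conormal bundle of $f^{-1}(S)$. By Kashiwara's equivalence, $N|_{f^{-1}(W)}$ is the direct image of a non-zero vector bundle $\mc{E}$ with integrable connection on $f^{-1}(S)$. Consequently $\mc{H}^b(f_+(N\oo\mc{L}))|_W$ is the $\mc{D}$--module direct image along $S\subset W$ of
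\[R^{2b}f_*\bigl(\Omega^{\bullet}_{f^{-1}(S)/S}\oo\mc{E}\oo\mc{L}\bigr),\]
where the relative de Rham complex now starts in degree zero. As this is the top cohomology, its fiber at $s\in S$ is $H^{2b}_{dR}(f^{-1}(s),\mc{E}\oo\mc{L})$, the space of coinvariants for the monodromy of $\mc{E}\oo\mc{L}$ on the coset $f^{-1}(s)$.

Fix $s\in S$. Since $\pi_1(B)$ is abelian, the monodromy representation of $\mc{E}|_{f^{-1}(s)}$ has a one-dimensional quotient $\chi$. We extend $\chi^{-1}$ from $\pi_1(B)$ to a character of $\pi_1(A)$, and let $\mc{L}$ be the corresponding flat line bundle. The coinvariants are then non-zero.
\end{proof}

\begin{theorem}\label{thm:holonomic}
For every holonomic complex $M$ on a complex abelian variety, we have $\cd(M)=\td(M)$.
\end{theorem}

\begin{proof}
We may assume that $M\neq 0$. The complex $\DR(M\oo\mc{L})$ is built from copies of $M\oo\mc{L}$ placed in non-positive degrees, so $\td(M)\leq\cd(M)$. In view of \eqref{eq:cdq}, it remains to prove that $\td(M)\geq q$, where $q=q_A(M)$.

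Choose $B$ and $f$ as in Theorem~\ref{thm:top}, let $b=\dim B$, and pick a coherent sheaf $\mc{F}$ on $B$ with $N=\mc{H}^q(M*\mc{F})\neq 0$. Let $\mc{L}$ be the flat line bundle given by Lemma~\ref{lem:detect}, and let $P$ be its underlying line bundle. By \eqref{eq:topf+},
\[\mc{H}^{q+b}\bigl(f_+((M*\mc{F})\oo\mc{L})\bigr)=\mc{H}^b(f_+(N\oo\mc{L}))\neq 0.\]
On the other hand, parts (b) and (d) of Lemma~\ref{lem:formal} give
\[f_+((M*\mc{F})\oo\mc{L})\simeq f_+(M\oo\mc{L})\oo_{\bb{C}}R\Gamma(B,\mc{F}\oo P).\]
The last factor has no cohomology above degree $b$, which forces $\tp(f_+(M\oo\mc{L}))\geq q$.

We apply Lemma~\ref{lem:toptd} to the holonomic complex $f_+(M\oo\mc{L})$ on $\bar{A}$, and then use \eqref{eq:projection}, to get
\[q\leq\tp(f_+(M\oo\mc{L}))\leq\td(f_+(M\oo\mc{L}))\leq\td(M).\qedhere\]
\end{proof}

\begin{remark}
The theorem fails for coherent $\mc{D}_A$--modules in general. If $L$ is ample and $M=\mc{D}_A\oo_{\mc{O}_A}L$, then $\DR(M\oo\mc{L})$ is quasi-isomorphic to an ample line bundle, so $\td(M)=0$. However, $M\oo L^{-2}$ is filtered by copies of $L^{-1}$, so $\cd(M)=g$.
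\end{remark}

\section{Open subsets in characteristic zero}\label{sec:charzero}

This section contains the formula for $\cd(U)$ over $\bb{C}$ and some of its consequences. We write $\tl{A}=\bb{C}^g$ for the universal cover of $A$ and $\Gamma=\pi_1(A)$, and we define $\nu(Y)$ as in \eqref{eq:defnu}.

\begin{theorem}\label{thm:charzero}
Let $Y\subsetneq A$ be a closed subset of a complex abelian variety of dimension $g$, and let $U=A\setminus Y$. With $\bb{L}$ running over the rank one complex local systems on $A$, we have
\[\cd(U)=\max\{i:H^{g+i}(U,\bb{L})\neq 0\text{ for some }\bb{L}\}=g-1-\nu(Y).\]
\end{theorem}

\begin{proof}
Let $j:U\to A$ be the inclusion, and consider the holonomic complex $M=Rj_*\mc{O}_U$. The projection formula gives $H^i(A,M\oo^L\mc{F})=H^i(U,\mc{F})$, so $\cd(M)=\cd(U)$. A flat line bundle $\mc{L}$ on $A$ restricts to a connection with regular singularities on $U$. If $\bb{L}$ is its local system of horizontal sections, the comparison theorem of Grothendieck and Deligne \cite{Del70} gives
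\[H^i(A,\DR(M\oo\mc{L}))=H^{g+i}(U,\bb{L}).\]
The first equality now follows from Theorem~\ref{thm:holonomic}.

For the second, we choose a triangulation of $A$ in which $Y$ is a subcomplex. Poincar\'e--Lefschetz duality gives
\begin{equation}\label{eq:duality}
H^{g+i}(U,\bb{L})\simeq H_{g-i}(A,Y;\bb{L}).
\end{equation}
The simplicial chain complex $C_{\bullet}(\tl{A},\tl{Y};\bb{C})$ is a bounded complex of finitely generated free $\bb{C}[\Gamma]$--modules. Its fibers at the maximal ideals of $\bb{C}[\Gamma]$ compute the groups $H_{\bullet}(A,Y;\bb{L})$ for all $\bb{L}$. By \eqref{eq:nakayama}, the least $d$ for which $H_d(A,Y;\bb{L})\neq 0$ for some $\bb{L}$ is the least $d$ for which
\[H_d(\tl{A},\tl{Y};\bb{C})=\tl{H}_{d-1}(\tl{Y},\bb{C})\]
is non-zero, namely $d=\nu(Y)+1$. We conclude by \eqref{eq:duality}.
\end{proof}

Part (a) of the following corollary is the case studied in \cite{HM68,Spe73}, and is included for comparison.

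\begin{corollary}\label{cor:applications}
Let $A$, $Y$ and $U$ be as in Theorem~\ref{thm:charzero}, with $Y$ non-empty.

(a) We have $\cd(U)\leq g-2$ if and only if $Y$ is connected and $\pi_1(Y)\to\pi_1(A)$ is surjective.

(b) If $Y$ is smooth and connected of codimension $c$, with ample normal bundle, then $\cd(U)\leq 2c-2$.

(c) A smooth connected subvariety $Y$ is ample in the sense of \cite{Ott12} if and only if its normal bundle is ample and $\nu(Y)=\dim Y$.

(d) The \'etale cohomological dimension of $U$ is at least $g+\cd(U)$.
\end{corollary}

\begin{proof}
The condition in (a) says that $\tl{Y}$ is connected, that is, $\nu(Y)\geq 1$.

Under the hypotheses of (b), Sommese's theorem states that $\pi_i(A,Y)=0$ for $i\leq g-2c+1$ (\cite{Som82}, see also \cite{Deb95}). It follows that $H_i(\tl{A},\tl{Y};\bb{Z})=0$ in the same range, so $\nu(Y)\geq g-2c+1$.

By \cite{Ott12}, a smooth subvariety of codimension $c$ is ample if and only if its normal bundle is ample and its complement has cohomological dimension $c-1$. This gives (c).

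For (d), let $d\leq\nu(Y)+1$ be the least integer with $H_d(\tl{A},\tl{Y};\bb{Z})\neq 0$. The residue fields at the maximal ideals of $\bb{Z}[\Gamma]$ are finite. Hence \eqref{eq:nakayama} provides a rank one local system $\bb{L}$ over a finite field with $H^{2g-d}(U,\bb{L})\simeq H_d(A,Y;\bb{L})\neq 0$. This group agrees with \'etale cohomology, and $2g-d\geq g+\cd(U)$.
\end{proof}

\begin{remark}
Let $C$ be a smooth projective curve of genus $g\geq 3$ with Jacobian $A$, and suppose that $d\geq 2$ is smaller than the gonality of $C$. The locus $W_d\subset A$ of effective divisor classes is isomorphic to the $d$-th symmetric product of $C$. By \cite{Mac62}, $\pi_1(W_d)=\pi_1(A)$ and $b_2(W_d)=b_2(A)+1$. Thus $\tl{W}_d$ is simply connected and $H_3(A,W_d;\bb{C})\neq 0$, so $\nu(W_d)=2$ and
\[\cd(A\setminus W_d)=g-3.\]
In particular, $W_d$ is not the set-theoretic intersection of fewer than $g-2$ ample divisors, although its codimension is $g-d$.
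\end{remark}

\section{Open subsets in positive characteristic}\label{sec:charp}

In this section $k$ is an algebraically closed field of characteristic $p>0$, and $\mc{I}$ is the ideal sheaf of $Y$. The argument depends only on Sections~\ref{subsec:cd} and~\ref{subsec:FM}.

\begin{theorem}\label{thm:charp}
For $0\leq r\leq g$, the following are equivalent:
\begin{enumerate}
\item $\cd(U)\leq g-r$.
\item There exists $e\geq 1$ such that the map \eqref{eq:frobenius} is zero for all $j<r$ and all $P\in\Pic^0(A)$.
\end{enumerate}
\end{theorem}

We write $F$ for the absolute Frobenius. It is flat, so $\mc{I}_e=F^{e*}\mc{I}$ is the ideal generated by the $p^e$-th powers of the sections of $\mc{I}$. These ideals are cofinal with the ordinary powers of $\mc{I}$, and therefore
\begin{equation}\label{eq:deligne}
H^i(U,\mc{F})=\varinjlim_e\Ext^i_A(\mc{I}_e,\mc{F})
\end{equation}
for every quasi-coherent sheaf $\mc{F}$ on $A$.

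Since $k$ is perfect, the projection $A^{(p)}\to A$ is an isomorphism of schemes. We use it to regard the Verschiebung as a finite flat endomorphism $v$ of the scheme $A$, with $v\circ F=F\circ v=[p]$. We use the same letter for $\hat{A}$, and recall that $v$ commutes with homomorphisms. The dual of the Frobenius isogeny is the Verschiebung, so \eqref{eq:isogeny} gives a natural isomorphism
\begin{equation}\label{eq:FV}
\Phi(F_*E)\simeq v^*\Phi(E).
\end{equation}

We write $K^{\vee}$ for the derived dual of a complex $K$, and $\tau_{\leq d}K$ for its canonical truncation. A morphism from $\tau_{\leq d}K$ to a sheaf placed in degree $d$ is determined by its effect on $\mc{H}^d$. Hence for any morphism $u:K\to K'$,
\begin{equation}\label{eq:truncation}
\text{if }\mc{H}^d(u)=0,\text{ then }\tau_{\leq d}K\to K\to K'\text{ factors through }\tau_{\leq d-1}K'.
\end{equation}

\begin{lemma}\label{lem:nilpotent}
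Let $w$ be a power of $v$, let $Q$ be a bounded complex of coherent sheaves on $\hat{A}$, and let $t:w^*Q\to Q$ be a morphism in the derived category, with iterates $t_n:w^{n*}Q\to Q$. Suppose that $t\oo^L k(x)$ induces zero on cohomology in all degrees $>c$, for every closed point $x$. Then some $t_n$ factors through $\tau_{\leq c}Q$.
\end{lemma}

\begin{proof}
We show by descending induction on $d\geq c$ that some iterate factors through $\tau_{\leq d}Q$. This is clear for $d\gg 0$. Suppose that $d>c$ and that $t_a$ lifts to $s:w^{a*}Q\to\tau_{\leq d}Q$. Let $\mc{G}=\mc{H}^d(Q)$. The composition
\[w^{(a+1)*}\tau_{\leq d}Q\lra w^{(a+1)*}Q\xrightarrow{\ w^{a*}t\ }w^{a*}Q\overset{s}{\lra}\tau_{\leq d}Q\]
induces $h=\mc{H}^d(t_{a+1}):w^{(a+1)*}\mc{G}\to\mc{G}$ on $\mc{H}^d$. Its source and target vanish above degree $d$, so on the $d$-th cohomology of the derived fibers at $x$ it induces $h\oo k(x)$. The middle arrow is zero on this cohomology by hypothesis, so $h\oo k(x)=0$ for every closed point $x$.

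The map $\mc{H}^d(t_{n(a+1)})$ is a composition of $n$ pull-backs of $h$, so its image lies in $\mf{m}_x^n\mc{G}$ for every $x$. By the Nullstellensatz with nilpotents \cite{EH79}, applied to the primary components of $\mc{G}$, there is an $n$ such that any local section lying in $\mf{m}_x^n\mc{G}$ for all closed points $x$ is zero. Thus $\mc{H}^d(t_{a'})=0$ for some $a'$. Now $t_{a+a'}=t_{a'}\circ w^{a'*}t_a$ factors through $\tau_{\leq d-1}Q$ by \eqref{eq:truncation}.
\end{proof}

\begin{lemma}\label{lem:serre}
Let $L$ be a symmetric ample line bundle on $A$, and let $\mc{N}_e=\Phi(F^e_*L)^{\vee}$. For every coherent sheaf $\mc{G}$ on $\hat{A}$, we have $H^i(\hat{A},\mc{G}\oo\mc{N}_e)=0$ for $i>0$ and $e\gg 0$.
\end{lemma}

\begin{proof}
Let $\varphi=\varphi_L$. By \eqref{eq:FV} and \eqref{eq:ample}, $\mc{N}_e$ is a vector bundle and $\varphi^*\mc{N}_e$ is a sum of copies of $v^{e*}L$. We have
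\[(v^{e*}L)^{p^e}=F^{e*}v^{e*}L=[p^e]^*L=L^{p^{2e}},\]
so $v^{e*}L$ differs from $L^{p^e}$ by a torsion line bundle, which lies in $\Pic^0(A)$. Serre vanishing holds uniformly for twists by $\Pic^0(A)$, so for $e\gg 0$ the projection formula gives
\begin{equation}\label{eq:uniform}
H^i(\hat{A},\mc{G}\oo\mc{N}_e\oo P\oo\varphi_*\mc{O}_A)=0\quad\text{for all }i>0\text{ and }P\in\Pic^0(\hat{A}).
\end{equation}

Fix such an $e$, and suppose that $i>0$ is maximal with $H^i(\hat{A},\mc{G}\oo\mc{N}_e\oo P')\neq 0$ for some $P'\in\Pic^0(\hat{A})$. For a suitable $P$ there is a surjection $P\oo\varphi_*\mc{O}_A\to P'$ whose kernel is an iterated extension of line bundles in $\Pic^0(\hat{A})$. By the maximality of $i$, it induces a surjection on $H^i(\hat{A},\mc{G}\oo\mc{N}_e\oo -)$, contradicting \eqref{eq:uniform}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charp}]
We let $Q_e=\Phi(\mc{I}_e)^{\vee}$ and $Q=Q_0$. The derived fiber of $Q_e$ at $P$ is the dual of $R\Gamma(A,\mc{I}_e\oo P)$, so $\tp(Q_e)\leq 0$.

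``$(1)\Rightarrow(2)$'': The inclusions $\mc{I}_{e+1}\subset\mc{I}_e$ induce maps $Q_e\to Q_{e+1}$. For an affine open subset $S\subset\hat{A}$, Grothendieck duality and \eqref{eq:deligne} give
\[\varinjlim_e H^0(S,\mc{H}^d(Q_e))=H^{g+d}(U\times S,\mc{P}^{-1}).\]
This vanishes for $d>-r$, because $U\times S\to U$ is affine. Since $\mc{H}^d(Q_e)$ is coherent, for such $d$ it maps to zero in $\mc{H}^d(Q_{e'})$ when $e'\gg e$. Applying \eqref{eq:truncation} repeatedly, we find $e\geq 1$ such that $Q_0\to Q_e$ factors through $\tau_{\leq -r}Q_e$. Passing to derived fibers and dualizing, we conclude that
\[H^j(A,\mc{I}_e\oo P')\lra H^j(A,\mc{I}\oo P')\]
is zero for all $j<r$ and all $P'\in\Pic^0(A)$. The map \eqref{eq:frobenius} factors through this one for $P'=P^{p^e}$, which proves (2).

``$(2)\Rightarrow(1)$'': For $a\geq 1$, let $\theta_a:\mc{I}\to F^a_*\mc{I}$ be the map $x\mapsto x^{p^a}$. By \eqref{eq:FV}, the morphisms $\Phi(\theta_a)^{\vee}:v^{a*}Q\to Q$ are the iterates of $\Phi(\theta_1)^{\vee}$. On derived fibers they induce the duals of the maps \eqref{eq:frobenius}. Hypothesis (2) and Lemma~\ref{lem:nilpotent} therefore provide an $a\geq 1$ such that $\Phi(\theta_a)^{\vee}$ factors through $\tau_{\leq -r}Q$.

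Let $L$ be a symmetric ample line bundle and let $j<r$. By \eqref{eq:parseval} and Serre duality on $\hat{A}$, the map
\begin{equation}\label{eq:theta}
H^j(A,\mc{I}\oo F^{e+a}_*L)\lra H^j(A,F^a_*\mc{I}\oo F^{e+a}_*L)
\end{equation}
induced by $\theta_a$ is dual to
\[H^{-j}(\hat{A},v^{a*}Q\oo\mc{N}_{e+a})\lra H^{-j}(\hat{A},Q\oo\mc{N}_{e+a}).\]
The latter factors through $H^{-j}(\hat{A},\tau_{\leq -r}Q\oo\mc{N}_{e+a})$. This group vanishes for $e\gg 0$, by Lemma~\ref{lem:serre} applied to the cohomology sheaves of $Q$. Hence \eqref{eq:theta} is zero for $e\gg 0$.

We now compose \eqref{eq:theta} with the map induced by the natural morphism
\[F^a_*\mc{I}\oo F^{e+a}_*L\lra F^a_*(\mc{I}\oo F^e_*L).\]
Under the identifications $\mc{I}\oo F^n_*L=F^n_*(\mc{I}_n\oo L)$, the composition becomes the map
\[H^j(A,\mc{I}_{e+a}\oo L)\lra H^j(A,\mc{I}_e\oo L)\]
induced by the inclusion $\mc{I}_{e+a}\subset\mc{I}_e$, which is therefore zero for $e\gg 0$. Serre duality on $A$ and \eqref{eq:deligne} yield
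\[H^{g-j}(U,L^{-1})=\varinjlim_e H^j(A,\mc{I}_e\oo L)^*=0\quad\text{for }j<r.\]
This applies to every positive power of a fixed symmetric ample line bundle, so $\cd(U)\leq g-r$ by \eqref{eq:testcd}.
\end{proof}

\end{document}
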